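\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Out}{\operatorname{Out}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[The non-coprime $k(GV)$ problem]{Conjugacy classes in imprimitive and extension field cosets and the non-coprime $k(GV)$ problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a completely reducible group of linear transformations of $V=\F_q^n$. We prove that the semidirect product $GV$ has at most $c^n|V|$ conjugacy classes, where $c$ is an absolute constant. Once $q$ exceeds an absolute constant, we obtain the best possible bound $(q^2+q-1)^{n/2}$. For such $q$ we also show that $G$ has at most $|V|$ classes, and that the same is true of $GV$ unless $G$ has a composition factor $PSL(m,q^b)$.
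\end{abstract}

\maketitle

\section{Introduction}

Write $k(X)$ for the number of conjugacy classes of a finite group $X$. Let $V$ be a vector space of dimension $n$ over the field $\F_q$ of characteristic $p$, let $G\le GL(V)$, and let $GV$ be the semidirect product. The $k(GV)$ theorem states that $k(GV)\le |V|$ if $p$ does not divide $|G|$. By Nagao \cite{Na}, this is equivalent to Brauer's $k(B)$ conjecture for $p$-solvable groups. Robinson and Thompson \cite{RT} proved it for large $p$, and the last case was settled in \cite{GMRS}.

The non-coprime $k(GV)$ problem asks how far $k(GV)$ can exceed $|V|$ when $G$ is only assumed to be completely reducible; see \cite{GT,Ke,GM}. (Some assumption is needed, since $GL(V)$ has abelian subgroups of order $q^{\lfloor n^2/4\rfloor}$.) Kov\'acs and Robinson \cite{KR} obtained a bound $c^n|V|$ for $p$-solvable groups. For arbitrary completely reducible groups, Liebeck and Pyber \cite{LP} showed that $k(G)\le |V|^{10}$, whence $k(GV)\le|V|^{11}$. Guralnick and Tiep \cite{GT} studied almost quasisimple groups, Guralnick and Mar\'oti \cite{GM} gave linear bounds for normalizers of groups of symplectic type and for metacyclic groups, and Keller \cite{Ke} gave partial reductions for imprimitive modules.

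As far as we know, it has remained open whether the Kov\'acs--Robinson bound holds in general. We understand that this question goes back to Pyber. Our first result answers it.

\begin{theorem}\label{thm:A}
There is an absolute constant $c$ such that $k(GV)\le c^n|V|$ for all $n$ and $q$ and every completely reducible subgroup $G$ of $GL(V)$.
\end{theorem}

An exponential factor cannot be avoided, because $k(AGL(2,q))=q^2+q-1$ and we can take direct powers. Over large fields these examples are extremal.

\begin{theorem}\label{thm:B}
There is an absolute constant $q_0$ such that if $q\ge q_0$ and $G\le GL(V)$ is completely reducible, then
\[ k(GV)\le (q^2+q-1)^{n/2}. \]
\end{theorem}

Note that $q_0$ does not depend on $n$, and that equality is attained for every even $n$. We can also say where any excess over $|V|$ comes from. If $S=PSL(m,Q)$ with $m\ge2$ and $Q$ a power of $q$, put $\phi(S)=k(AGL(m,Q))/Q^m$. This lies between $1$ and $Q/(Q-1)$. Put $\phi(S)=1$ for all other simple groups, and let $\phi(G)$ be the product of $\phi(S)$ over the composition factors of $G$, with multiplicity.

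\begin{theorem}\label{thm:C}
If $q\ge q_0$ and $G\le GL(V)$ is completely reducible, then $k(GV)\le \phi(G)|V|$.
\end{theorem}

Equality holds when $GV$ is any direct product of groups $AGL(m,q^b)$. Since $\phi(G)=1$ for a $p'$-group, Theorem \ref{thm:C} contains the $k(GV)$ theorem for large fields, which is not used in the proof. For the linear group itself we prove the following, which is close to being attained by a Singer cycle.

\begin{theorem}\label{thm:D}
If $q\ge q_0$ and $G\le GL(V)$ is completely reducible, then $k(G)\le |V|$.
\end{theorem}

The proofs use the classification of finite simple groups. We have not computed $c$ or $q_0$, and we do not determine the sharp bounds for the finitely many fields with $q<q_0$.

The main idea comes from Fulman and Guralnick's solution of the Boston--Shalev conjecture \cite{FG}. They observed that a coset of the base group of $GL(m,q)\wr S_t$ has at most $q^{mj}$ classes if the corresponding permutation has $j$ cycles. Similarly, by Shintani descent, an outer coset of $GL(n/b,q^b).b$ has at most $q^{n/b}$ classes for $b$ prime. We show that, up to a factor $c^n$, both estimates hold for the cosets of an arbitrary completely reducible group, even after the translations are adjoined (Theorem \ref{thm:coset}). Applied only to the summands which a coset moves, this gives an induction with no loss. The plan of attacking the $k(GV)$ problem by counting the stable classes of a normal subgroup is due to Keller \cite{Ke}.

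Section \ref{sec:back} collects known results on classes in cosets, permutation groups and simple groups. Section \ref{sec:linear} reduces class counting to counting characteristic polynomials. Section \ref{sec:coset} proves the estimate for imprimitive and extension field cosets. Section \ref{sec:prim} treats the groups to which the induction does not apply, and Section \ref{sec:proofs} deduces the four theorems above.

\section{Background}\label{sec:back}

The letters $c$ and $C$ denote absolute constants, which may change from one occurrence to the next. Logarithms are to base $2$. We write $\Fb$ for the algebraic closure of $\F_q$, put $\Vb=V\otimes\Fb$, and let $\sigma$ be the $q$-Frobenius map on $\Fb$ and on $\Vb$. It commutes with $GL(V)$.

\subsection{Classes in cosets}

If $N$ is normal in $X$ and $x\in X$, let $k(Nx)$ be the number of orbits of $N$ acting by conjugation on $Nx$.

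\begin{lemma}\label{lem:cosets}
Let $N$ be a normal subgroup of a finite group $X$, and let $x\in X$.
\begin{enumerate}
\item $k(Nx)$ is the number of $x$-stable classes of $N$. In particular $k(Nx)\le k(N)$.
\item If $M\le N$ is normal in $\langle N,x\rangle$, then
\[ k(Nx)\le k((N/M)x)\max_{y\in Nx}k(My)\le k((N/M)x)\,k(M). \]
\item If $N\ne X$, then $k(X)\le\frac12k(N)+\frac32\sum_y k(Ny)$, where $Ny$ runs over representatives of the nontrivial classes of $X/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both numbers in (1) equal $|N|^{-1}$ times the number of commuting pairs in $N\times Nx$. For (2), choose a coset $My$ in each orbit of $N/M$ on $(N/M)x$. Every $N$-orbit on $Nx$ meets one of these. For (3), the number of classes of $X$ outside $N$ is at most $\sum_yk(Ny)$. The number inside $N$ is at most the number of orbits of any one $\langle y\rangle$ on the classes of $N$, and so at most $(k(N)+k(Ny))/2$.
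\end{proof}

Taking $x=1$ in (2) gives $k(N)\le k(M)k(N/M)$. The same inequality therefore holds for $k^*$, where $k^*(X)$ is the maximum of $k(Y)$ over the subgroups $Y$ of $X$.

For $g,z\in GL(V)$, let $V^g$ be the fixed space of $g$ and put
\[ d(g,z)=\dim V/([V,g]+[V,z])\le\min(\dim V^g,\dim V^z). \]

\begin{lemma}\label{lem:pairs}
If $x\in GL(V)$ normalizes $G\le GL(V)$, then
\[ k(GVx)=\frac1{|G|}\sum_{\substack{g\in G,\ z\in Gx\\ gz=zg}}q^{d(g,z)}\le\sum_g\max_{z\in Gx}q^{d(g,z)}, \]
where the last sum is over representatives of the $x$-stable classes of $G$.
\end{lemma}

\begin{proof}
The commuting lifts of a commuting pair $(g,z)$ are parametrized by the kernel of a linear map $V\oplus V\to V$ with image $[V,g]+[V,z]$. So there are $|V|q^{d(g,z)}$ of them, which gives the equality. For given $g$ there are $|C_G(g)|$ choices of $z$ if the class of $g$ is $x$-stable, and none otherwise.
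\end{proof}

\subsection{Permutation groups}

By \cite{LP}, $k^*(S_t)\le2^{t-1}$. We also need a count by the number of moved points.

\begin{lemma}\label{lem:perm}
A primitive permutation group $P$ has at most $c^s$ classes of elements moving exactly $s$ points.
\end{lemma}

\begin{proof}
Let $t$ be the degree and let $s\ge2$. If $P$ contains $A_t$, the number is at most twice the number of partitions of $s$. Otherwise every nontrivial element moves at least $2(\sqrt t-1)$ points \cite{LSa}. By \cite{Ma}, $k(P)$ is at most the number of partitions of $t$, which is at most $e^{\pi\sqrt{2t/3}}$. The result follows.
\end{proof}

\subsection{Simple groups}\label{ss:simple}

Every nonabelian finite simple group $S$ is generated by two elements. A theorem of Liebeck and Shalev \cite{LSh} says that if $B$ is a normal subset of $S$ with $|B|>1$, then $B^j=S$ for all $j\ge C\log|S|/\log|B|$.

Let $\Lie(p)$ be the set of simple groups $\mathbf L^F/Z(\mathbf L^F)$, where $\mathbf L$ is a simply connected simple algebraic group over $\Fb$ and $F$ is a Steinberg endomorphism. Let $L$ be a finite quasisimple group with a faithful irreducible module $M$ of dimension $m$ over $\Fb$, and put $S=L/Z(L)$.

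Suppose first that $S\notin\Lie(p)$. If $S=A_t$ with $t\ge9$, then $t\le m+2$. If $S$ has rank $r$ over a field $\F_u$ of another characteristic, then $u^{r/2}\le Cm$ by the Landazuri--Seitz bounds; see \cite[\S5.3]{KL}. Only finitely many other groups remain. Hence $|S|$ is bounded in terms of $m$, and
\begin{equation}\label{eq:cross}
k^*(S)\le c^m,\qquad |\Out(S)|\le c^m.
\end{equation}

Suppose now that $S\in\Lie(p)$, that $\mathbf L$ has rank $r$, and that $S$ is defined over $\F_{p^e}$. Since $Z(L)$ is a $p'$-group, $L$ is a quotient of $\mathbf L^F$. Call $M$ \emph{natural} if $L$ is classical and $M$ is its natural module, up to duality and Frobenius twist. We use the following facts.
\begin{enumerate}
\item[(a)] $M$ extends to $\mathbf L$. It has a unique expression $\bigotimes_{i=0}^{e-1}M_i^{(p^i)}$ as a twisted tensor product of restricted modules (with the usual convention for Suzuki and Ree groups). These are Steinberg's theorems; see \cite[\S5.4]{KL}.
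\item[(b)] We have $r\le m$, and $r\le C\sqrt m$ unless $M$ is natural \cite[\S5.4]{KL}.
\item[(c)] If $\mathbf C$ is a connected reductive $F$-stable subgroup of $\mathbf L$, then $\mathbf C^F$ has at most $c^r$ unipotent classes. Indeed, both the number of unipotent classes of $\mathbf C$ and the orders of their component groups are at most $c^r$ by the classification in \cite{LSe}, and Lang's theorem applies.
\item[(d)] We have $k(\mathbf L^F)\le 27.2\,p^{er}$ and $k(SL(m,q))\le q^{m-1}+68q^{m-2}$ \cite[Theorem 1.1]{FG2}. Also $k(GL(m,q))\le q^m$; see \cite{FG2}.
\end{enumerate}

\begin{lemma}\label{lem:defining}
Suppose that $S\in\Lie(p)$.
\begin{enumerate}
\item The stabilizer of $M$ in $\Out(S)$ has order at most $Cm^2$.
\item If $M$ is not natural and all elements of $L$ have characteristic polynomial over $\F_q$, then $k(L)\le q^{C\sqrt m\log m}$.
\item At most $c^m$ classes of $L$ have a multiset of eigenvalues proportional to a given multiset.
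\end{enumerate}
\end{lemma}

\begin{proof}
Let $J\subseteq\mathbb Z/e$ be the set of $i$ for which $M_i$ is nontrivial, so $1\le|J|\le\log m$. Diagonal automorphisms stabilize $M$, and field automorphisms translate $J$. Thus at most $3|J|$ field automorphisms stabilize $M$. There are at most $r+3$ diagonal and $6$ graph automorphisms, which proves (1).

In (2), $M$ is isomorphic to its $\sigma$-twist, so $J$ is invariant under translation by $\log_pq$. Hence $p^e\le q^{|J|}$. Now use (b) and (d).

For (3), we may count classes of $\mathbf L^F$. Determinants are $1$, so at most $m$ multisets of eigenvalues are involved. Fix one. Semisimple centralizers in $\mathbf L$ are connected. So by (c) and Lang's theorem, it suffices to bound the number of semisimple classes of $\mathbf L$ with these eigenvalues. If $M$ is natural, there are at most $4$.

Otherwise, take class representatives $h$ in a maximal torus. The rank one subgroup belonging to a simple root $\alpha$ has a nontrivial composition factor on $M$, so some $p^i\alpha$ is a difference of two weights of $M$. Hence $\alpha(h)$ has at most $m^2$ possible values. These values determine $h$ modulo $Z(\mathbf L)$. So there are at most $(r+3)m^{2r}$ classes, which is at most $c^m$ by (b).
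\end{proof}

\section{Some results on linear groups}\label{sec:linear}

Call a finite group $R$ \emph{$p$-reductive} if $R/Z(R)$ is a direct product, possibly empty, of groups in $\Lie(p)$. This property passes to normal subgroups and to subdirect products.

A finite irreducible subgroup $H$ of $GL(W)=GL(m,\Fb)$ is \emph{quasiprimitive} if $W$ is homogeneous for each normal subgroup of $H$. Primitive groups are quasiprimitive. We recall the standard description of such groups (compare \cite{As}).

The center $Z$ of $H$ consists of scalars and contains every abelian normal subgroup. So the Fitting subgroup $F(H)$ is a central product of $Z$ and extraspecial groups of orders $\ell^{1+2a_\ell}$, for certain primes $\ell\ne p$. The generalized Fitting subgroup $F^*(H)$ is a central product of $F(H)$ and the components $L_1,\dots,L_t$. The restriction of $W$ to $L_i$ is a multiple of one irreducible module, of dimension $m_i\ge2$, and
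\begin{equation}\label{eq:dims}
\prod_\ell \ell^{a_\ell}\prod_i m_i\ \text{ divides }\ m.
\end{equation}
Finally, $C_H(F^*(H)/Z)=F(H)$.

Put $S_i=L_iZ/Z$. Let $H^\circ$ be the product of $Z$ and those $L_i$ for which $S_i\in\Lie(p)$. It is a $p$-reductive characteristic subgroup.

\begin{lemma}\label{lem:index}
With this notation, $|H:F^*(H)|\le c^m$ and $k^*(H/H^\circ)\le c^m$. Moreover $|H:H^\circ|$ is bounded in terms of $m$.
\end{lemma}

\begin{proof}
The group $H/F^*(H)$ embeds in $\prod_\ell GL(2a_\ell,\ell)\times\Out(S_1\times\dots\times S_t)$. By \eqref{eq:dims}, the first factor has order at most $m^{4\log m}$, while $t\le\log m$ and $\sum m_i\le m$. The normalizer of $L_i$ stabilizes its irreducible constituent. So it induces at most $c^{m_i}$ outer automorphisms, by \eqref{eq:cross} and Lemma \ref{lem:defining}(1). This gives the first assertion. The others follow since $F^*(H)/H^\circ$ is the direct product of a group of order at most $m^2$ and the $S_i\notin\Lie(p)$.
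\end{proof}

The next result is a version for class numbers of the modular Jordan theorems of Weisfeiler, Larsen--Pink and Collins.

\begin{prop}\label{prop:jordan}
Let $Y$ be a finite subgroup of $GL(n,\Fb)$, and let $G$ be a normal subgroup with $O_p(G)=1$. Then $G$ contains a $p$-reductive subgroup $R$, normal in $Y$, with $k(G/R)\le c^n$.
\end{prop}

\begin{proof}
The kernel of $Y$ on the direct sum of its composition factors is a $p$-group, so it meets $G$ trivially. We may therefore assume that $Y$ is completely reducible. Every irreducible module is induced from a primitive one. So $Y$ permutes the summands of a decomposition $\Fb^n=W_1\oplus\dots\oplus W_t$ in which the stabilizer of $W_i$ induces a primitive group $H_i$ on $W_i$.

Let $R$ consist of the elements of $G$ which stabilize each $W_i$ and induce an element of $H_i^\circ$ on it. Then $R$ is normal in $Y$, and its image on $W_i$ is normal in $H_i^\circ$. Hence $R$ is $p$-reductive. The group $G/R$ has a subnormal series whose factors embed in $S_t$ and in the groups $H_i/H_i^\circ$. So $k(G/R)\le2^t\prod_ic^{\dim W_i}$.
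\end{proof}

\begin{prop}\label{prop:polys}
Let $R\le GL(n,\Fb)$ be completely reducible and $p$-reductive, and let $\mathcal M$ be the set of isomorphism classes of its irreducible constituents. Given polynomials $f_M$ for $M\in\mathcal M$, at most $c^n$ classes of $R$ have characteristic polynomial $f_M$ on $M$ for all $M$.
\end{prop}

\begin{proof}
Write such an element as $g=z\prod_Lg_L$, with $z$ central and $g_L$ in the component $L$. Fix $M\in\mathcal M$, of dimension $m$. It is a tensor product of irreducible modules $M_L$, of dimensions $m_L\ge2$, for the components acting nontrivially on it.

A scalar multiple of the multiset of eigenvalues of $g_L$ on $M_L$ is contained in the multiset of roots of $f_M$. This leaves at most $\binom m{m_L}$ possibilities up to scalars. At most one $m_L$ exceeds $\sqrt m$, so
\[ \prod_L\binom m{m_L}\le2^m m^{\sqrt m\log m}\le c^m. \]
By Lemma \ref{lem:defining}(3), the classes of these $g_L$ can be chosen in at most $c^m$ ways. Every component acts nontrivially on some $M$. Hence there are at most $c^n$ possibilities for the class of $gZ(R)$ in $R/Z(R)$.

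Finally, suppose that $w$ is central and that $g$ and $gw$ have the same polynomials. Taking determinants shows that $w$ acts on each $M$ as a $(\dim M)$-th root of unity. So there are at most $\prod_M\dim M\le2^n$ choices for $w$.
\end{proof}

\section{Imprimitive and extension field cosets}\label{sec:coset}

Over $\Fb$, the two families of \cite{FG} can be treated together. A direct sum decomposition of $V$ gives summands of $\Vb$ fixed by $\sigma$, and an extension field structure gives summands permuted cyclically by $\sigma$.

\begin{theorem}\label{thm:coset}
Let $G\le GL(V)$ be completely reducible, and let $x\in GL(V)$ normalize $G$. Suppose that $\Vb=V_1\oplus\dots\oplus V_t$, where the $V_i$ are $G$-submodules permuted by both $x$ and $\sigma$. Let $U$ be the sum of one $V_i$ from each cycle of $x$. Then
\[ k(GVx)\le c^nq^{\dim U}. \]
In particular, $k(GVx)\le c^nq^{n/2}$ if $x$ moves every $V_i$.
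\end{theorem}

\begin{proof}
Take $R$ from Proposition \ref{prop:jordan}, with $Y=\langle G,x\rangle$. By Lemma \ref{lem:cosets}, it suffices to prove the same bound for $k(RVy)$, where $y\in Gx$. Note that $y$ permutes the $V_i$ as $x$ does.

Let $\mathcal M$ be the set of isomorphism classes of irreducible constituents of $R$ on $\Vb$. Then $y$ and $\sigma$ induce commuting permutations of $\mathcal M$. For an orbit $\mathcal O$ of $y$ on $\mathcal M$, let $m_{\mathcal O}$ be the dimension of its members, and let $e_{\mathcal O}$ be the number of composition factors of $U$ which belong to $\mathcal O$. Then
\[ e_{\mathcal O}\ge1,\qquad \sum_{\mathcal O}e_{\mathcal O}m_{\mathcal O}=\dim U. \]
The number $e_{\mathcal O}$ does not depend on which summands are chosen to form $U$. Since $\sigma U$ is another such choice, $e_{\sigma\mathcal O}=e_{\mathcal O}$.

Suppose that the class of $g\in R$ is $y$-stable. Then $g$ has the same characteristic polynomial $f_{\mathcal O}$ on all members of $\mathcal O$, and $f_{\sigma\mathcal O}=f_{\mathcal O}^\sigma$. If $z\in Ry$, then $U$ maps onto $\Vb/[\Vb,z]$. So, writing $\mu(f)$ for the multiplicity of $1$ as a root of $f$,
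\[ d(g,z)\le\dim U/[U,g]\le\sum_{\mathcal O}e_{\mathcal O}\,\mu(f_{\mathcal O}). \]
Lemma \ref{lem:pairs} and Proposition \ref{prop:polys} now give
\[ k(RVy)\le c^n\sum_{(f_{\mathcal O})}\prod_{\mathcal O}q^{e_{\mathcal O}\mu(f_{\mathcal O})}, \]
where the sum is over families of monic polynomials of degrees $m_{\mathcal O}$ satisfying $f_{\sigma\mathcal O}=f_{\mathcal O}^\sigma$.

This sum factors over the cycles of $\sigma$ on the set of orbits $\mathcal O$. Consider a cycle of length $b$, with parameters $m$ and $e$. Its polynomials are determined by one monic polynomial of degree $m$ over $\F_{q^b}$. So its factor is at most
\[ \sum_{j=0}^mq^{b(m-j)}q^{bej}\le(m+1)q^{bem}. \]
The product of these bounds is at most $2^nq^{\dim U}$, as required.
\end{proof}

\section{Quasiprimitive groups}\label{sec:prim}

The main result of this section is the following. Subsection \ref{ss:SL} deals with groups containing $SL(V)$. Subsections \ref{ss:large} and \ref{ss:small} treat the other groups in large and in bounded dimension.

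\begin{theorem}\label{thm:prim}
There is an absolute constant $q_1$ such that if $q\ge q_1$ and $G\le GL(V)$ is quasiprimitive on $\Vb$, then either $k(GV)\le|V|$, or $n\ge2$ and $G=GL(V)$.
\end{theorem}

\subsection{Groups containing $SL(n,q)$}\label{ss:SL}

Let $D\le\F_q^*$, and let $G_i$ be the group of matrices in $GL(i,q)$ with determinant in $D$. Suppose that $G=G_n$. If $n=1$, then $k(GV)=|D|+(q-1)/|D|\le q$. If $n\ge2$, then $G$ is transitive on the nontrivial characters of $V$, with stabilizer $\F_q^{n-1}G_{n-1}$. Clifford theory and induction give the known formula (compare \cite{FG3})
\begin{equation}\label{eq:AGL}
k(GV)=\frac{q-1}{|D|}+\sum_{i=1}^nk(G_i).
\end{equation}
If $D$ is proper, then $k(G_i)\le|D|\,k(SL(i,q))\le(\frac12+\frac{34}q)q^i$. So $k(GV)\le q^n$ for large $q$.

Counting characteristic polynomials shows that $k(GL(i,q))\ge q^i-q^{i-1}$. Also $k(GL(2,q))=q^2-1$. So for $D=\F_q^*$, formula \eqref{eq:AGL} gives
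\begin{equation}\label{eq:AGL2}
q^n\le k(AGL(n,q))\le\frac{q^{n+1}}{q-1},\qquad k(AGL(2,q))=q^2+q-1.
\end{equation}

For the rest of this section, $n\ge2$, and $G$ is quasiprimitive on $\Vb$ and does not contain $SL(V)$. We use the notation of Section \ref{sec:linear} with $H=G$, and put $s(g)=\dim[V,g]$.

\subsection{Preliminaries on polynomials}

We consider three sets $\mathcal P$ of monic polynomials with nonzero constant term, each with a parameter $u$:
\begin{enumerate}
\item all such polynomials over $\F_u$;
\item those over $\F_{u^2}$ whose multiset of roots is stable under $\lambda\mapsto\lambda^{-u}$;
\item those over $\F_q$ whose multiset of roots is stable under inversion, with $u=\sqrt q$.
\end{enumerate}
Each set has at most $2u^d$ members of degree $d$.

If a component of $G$ has $\Vb$ as a natural module, then its characteristic polynomials lie in one of these sets, with $u\le\sqrt q$. Indeed its traces lie in $\F_q$, so it is $SL(n,u)$ with $\F_u$ a proper subfield of $\F_q$, or $SU(n,u)$ with $\F_{u^2}\subseteq\F_q$, or it is symplectic or orthogonal.

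\begin{lemma}\label{lem:roots}
For $j\ge0$, at most $4mu^{j+1}$ members of $\mathcal P$ of degree $m$ have a root of multiplicity at least $m-j$.
\end{lemma}

\begin{proof}
We may assume that $\mu=\lceil m-j\rceil\ge1$. Such a polynomial is $h^\mu f$ with $h,f\in\mathcal P$ and $d=\deg h\ge1$. For each $d$ there are at most $4u^{d+m-d\mu}\le4u^{j+1}$ choices.
\end{proof}

\subsection{Large dimension}\label{ss:large}

Put $R=F^*(G)$. Let $\nu(g)$ be the codimension of a largest eigenspace of $g$ on $\Vb$. This is a class function on $G/Z$, with $\nu(g^{-1})=\nu(g)$ and $\nu(gh)\le\nu(g)+\nu(h)$.

If $g\in R/Z$ has coordinate $g_i$ in $S_i$, then
\begin{equation}\label{eq:tensor}
\nu(g)\ge\nu(g_i).
\end{equation}
To see this, write a lift of $g$ as $l\otimes g'$ with $l\in L_i$, and put $g'$ in triangular form.

\begin{lemma}\label{lem:few}
There is an absolute constant $\eta>0$ such that the set $A=\{g\in G:s(g)\le\eta n\}$ satisfies $|A|^2\le|R|/3$.
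\end{lemma}

\begin{proof}
A noncentral element of $F(G)$ is conjugate to a different scalar multiple of itself, so it has $\nu\ge n/2$. Each $S_i$ also contains an element with $\nu\ge n/2$. Otherwise lifts of two generators would have a common eigenvector, whereas $L_i$ has no one-dimensional submodule.

Let $B_i=\{g\in S_i:\nu(g)\le2\eta n\}$. Then $B_i^j\ne S_i$ whenever $j<1/(4\eta)$. By the Liebeck--Shalev theorem, we can therefore choose an absolute $\eta<1/4$ such that $|B_i|\le|S_i|^{1/6}$.

Let $g\in A$. For each $x\in R/Z$ we have $\nu([g,x])\le2\eta n<n/2$. So $g$ centralizes $F(G)/Z$. If $g$ did not normalize $S_i$, then for every $x\in S_i$ the $S_i$-coordinate of $[g,x]$ would be $x$, contradicting \eqref{eq:tensor}. Hence $g$ normalizes $S_i$. Its action on $S_i$ is determined by its commutators with two generators, and these lie in $B_i$. So $g$ can act on $R/Z$ in at most $\prod_i|S_i|^{1/3}$ ways.

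If $g,g'\in A$ act in the same way, then $g^{-1}g'$ lies in $F(G)$ and has $s(g^{-1}g')<n/2$. This forces $g=g'$. Thus $|A|\le\prod_i|S_i|^{1/3}$. If $G$ has a component, then $|A|^2/|R|\le60^{-1/3}<1/3$. If not, then $|A|=1$ and $|R/Z|\ge4$.
\end{proof}

\begin{lemma}\label{lem:count}
At most $c^nq^{s/2+C\sqrt n\log^2n}$ classes of $R$ have $s(g)=s$.
\end{lemma}

\begin{proof}
Since $|Z|<q$, it suffices to count the images of these classes in $R/Z$. The factor $F(G)/Z$ and the $S_i\notin\Lie(p)$ together have at most $c^n$ classes.

Let $L=L_i$ with $S_i\in\Lie(p)$, and let $M$ be its irreducible constituent, of dimension $m$. Characteristic polynomials on $M$ are defined over $\F_q$, because their $(n/m)$-th powers are. So $k(L)\le(cq)^m$ by Lemma \ref{lem:defining}(3). The components with $m\le\sqrt n$ therefore contribute a factor of at most $(cq)^{\sqrt n\log n}$.

At most one component has $m>\sqrt n$. By \eqref{eq:tensor}, a lift to this component of the coordinate of $g$ has an eigenvalue on $M$ of multiplicity at least $m-sm/n$. If $m\le n/2$, apply Lemma \ref{lem:roots} with $u=q$. If $m=n$ and $M$ is natural, apply it with $u\le\sqrt q$. In both cases there are at most $4nq^{s/2+1}$ characteristic polynomials, each accounting for at most $c^n$ classes. If $m=n$ and $M$ is not natural, use Lemma \ref{lem:defining}(2).
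\end{proof}

Summing the formula of Lemma \ref{lem:pairs} over the cosets of $R$ in $G$ gives
\[ k(GV)\le\frac1{|R|}\sum_{\substack{g\in R,\ z\in G\\ gz=zg}}q^{d(g,z)}. \]
The pairs in $A\times A$ contribute at most $|V|/3$. Every other pair satisfies $d(g,z)\le n-\max(s(g),\eta n)$, and each $g$ commutes with at most $|G:R|\,|C_R(g)|$ elements $z$. By Lemmas \ref{lem:index} and \ref{lem:count}, these pairs contribute at most
\[ c^nq^{C\sqrt n\log^2n}\sum_{s=0}^nq^{s/2+n-\max(s,\eta n)}\le(n+1)c^nq^{C\sqrt n\log^2n-\eta n/2}|V|. \]
Fix $n_0$ so that $C\sqrt n\log^2n\le\eta n/4$ for all $n\ge n_0$. For these $n$ the right side is at most $(2cq^{-\eta/4})^n|V|$, which is less than $|V|/2$ once $q$ exceeds an absolute constant. This proves Theorem \ref{thm:prim} for $n\ge n_0$.

\subsection{Bounded dimension}\label{ss:small}

Now let $2\le n<n_0$. Implied constants depend only on $n_0$.

We use the following consequence of a theorem of Larsen and Pink \cite[Theorem 0.5]{LaP}. There is an integer $D=D(n)$ such that each finite subgroup of $GL(n,\Fb)$ satisfies one of these conditions:
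\begin{enumerate}
\item[(i)] it lies in a proper closed subgroup $\mathbf H$ defined by polynomials of degree at most $D$ in the matrix entries;
\item[(ii)] its projective image lies between $PGL_n^F$ and the derived subgroup of $PGL_n^F$, which is simple, for some Steinberg endomorphism $F$.
\end{enumerate}

\begin{lemma}\label{lem:torus}
If $\mathbf H\le GL(n,\Fb)$ is closed, irreducible and primitive, and contains $T_1=\{\operatorname{diag}(\lambda,1,\dots,1):\lambda\ne0\}$, then $\mathbf H=GL(n,\Fb)$.
\end{lemma}

\begin{proof}
The identity component of $\mathbf H$ acts homogeneously. As $T_1$ has a one-dimensional weight space, it acts irreducibly, and so it is reductive. Choose a maximal torus $T$ containing $T_1$. The line moved by $T_1$ is a weight space of $T$.

Each Weyl conjugate of the cocharacter defining $T_1$ scales one weight line and fixes the other weight spaces. The sum of the distinct conjugates is Weyl invariant, hence central, hence scalar. So there are $n$ such lines, $T$ is a maximal torus of $GL(n,\Fb)$, and the Weyl group is transitive on the lines. The only root subsystem of $A_{n-1}$ with this property is $A_{n-1}$ itself.
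\end{proof}

If $G$ is primitive on $\Vb$, let $N=G^\circ$. Otherwise let $N$ be the intersection of $G^\circ$ with the kernel of $G$ on a system of imprimitivity. Then $N$ is normal, $p$-reductive, and of index $O(1)$.

\begin{lemma}\label{lem:small}
For $1\le s\le n$, the number of classes of $N$ with $s(g)=s$ is $O(q^{s-1/2})$.
\end{lemma}

\begin{proof}
Since $N$ acts homogeneously, Proposition \ref{prop:polys} shows that it suffices to count characteristic polynomials. These have the form $(X-1)^{n-s}f$ with $\deg f=s$.

Call $f$ \emph{dependent} if its roots satisfy a relation $\prod\lambda_i^{a_i}=1$, where the integers $a_i$ are not all zero and $|a_i|\le D$. Clearing denominators in all such relations and multiplying them together gives a nonzero symmetric polynomial of bounded degree. So only $O(q^{s-1})$ polynomials over $\F_q$ are dependent.

If $G$ is imprimitive on $\Vb$, then $N$ is reducible and homogeneous. Each root of $f$ is then either repeated or equal to $1$, so $f$ is dependent.

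Suppose that $G$ is primitive and (i) holds. In a suitable basis, the semisimple part $h$ of $g$ lies in the torus $T_s=\{\operatorname{diag}(\lambda_1,\dots,\lambda_s,1,\dots,1)\}$. By Lemma \ref{lem:torus}, $T_s\not\le\mathbf H$. So a nonzero polynomial of degree at most $D$ in $\lambda_1,\dots,\lambda_s$ vanishes on $\langle h\rangle$. By linear independence of characters, two of its monomials agree on $h$. Again $f$ is dependent.

Suppose finally that $G$ is primitive and (ii) holds. Then $N=ZL$, where $L$ is $SL(n,u)$ or $SU(n,u)$ on its natural module and $u\le\sqrt q$. Write $g=zl$. If $s=n$, there are $O(qu^{n-1})=O(q^{n-1/2})$ polynomials in all.

If $s<n$, then $z^{-1}$ is an eigenvalue of $l$ of multiplicity at least $n-s$. By Lemma \ref{lem:roots}, $O(u^{s+1})$ members of the relevant $\mathcal P$ have a root of that multiplicity. The group of scalars in $GL(n,u)$ or $U(n,u)$, of order $u\mp1$, acts on these polynomials. Its orbits have length at least $(u-1)/n$, and each contains at most $n$ polynomials of determinant $1$. So there are $O(u^s)$ choices for the polynomial of $l$, and then at most $n$ choices for $z$. As $u^s\le q^{s-1/2}$, the proof is complete.
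\end{proof}

Let $\Sigma$ be the sum of $|V^g|$ over representatives of the nontrivial classes of $N$. By Lemma \ref{lem:small}, $\Sigma=O(q^{n-1/2})$. Since $G\ne1$, at most $(q^n+q^{n-1})/2$ classes of $GV$ lie in $V$. At most $\Sigma$ further classes lie in $NV$. For $y\in G\setminus N$, Lemma \ref{lem:pairs} gives $k(NVy)\le q^{n-1}+\Sigma$, the first term coming from $g=1$. Hence
\[ k(GV)\le\tfrac12q^n+O(q^{n-1/2}). \]
This completes the proof of Theorem \ref{thm:prim}.

\section{Proofs of the theorems}\label{sec:proofs}

Theorem \ref{thm:A} is the case $x=1$, $t=1$ of Theorem \ref{thm:coset}.

\begin{proof}[Proof of Theorems \ref{thm:B} and \ref{thm:C}]
Let $B(G,V)$ denote either $(q^2+q-1)^{n/2}$ or $\phi(G)q^n$. For large $q$, both choices have the following properties.
\begin{enumerate}
\item $|V|\le B(N,V)\le B(G,V)$ for every normal subgroup $N$ of $G$.
\item If $V=V'\oplus V''$ as a $G$-module and $K=C_G(V'')$, then $B(G,V)=B(K,V')B(G/K,V'')$.
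\item $B$ does not increase when $V$ is regarded as a $G$-module over a larger field.
\item $k(GV)\le B(G,V)$ when $G=GL(V)$.
\end{enumerate}
Here (4) follows from \eqref{eq:AGL2}, since $q/(q-1)<(1+q^{-1}-q^{-2})^{3/2}$ for large $q$.

Let $q_0\ge q_1$ be a large absolute constant. Among the counterexamples with $q\ge q_0$, choose one with $n$ minimal, and then with $|G|$ minimal. Recall that normal subgroups of completely reducible groups are completely reducible.

In the situation of (2), $KV'$ is normal in $GV$ with quotient $(G/K)V''$. So $V$ is irreducible, by Lemma \ref{lem:cosets}(2) and minimality. By (3) it is absolutely irreducible. By Theorem \ref{thm:prim}, together with (1) and (4), $G$ is not quasiprimitive on $\Vb$.

Thus some normal subgroup has at least two homogeneous components on $\Vb$, and these are permuted by $G$ and by $\sigma$. Among all decompositions of $\Vb$ into at least two summands permuted by $G$ and $\sigma$, choose one with the fewest summands. Let $P=G/N$ be the transitive group induced on them. The orbits of $\sigma$ are blocks for $P$, so by minimality $\sigma$ is either trivial or transitive on the summands. In the second case $P$ is generated by the permutation induced by $\sigma$. In both cases every block system for $P$ is $\sigma$-stable, so $P$ is primitive.

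Suppose that $x\in G\setminus N$ moves exactly $s$ summands. The sum of the moved summands and the sum of the others are $\sigma$-stable. They therefore come from a decomposition $V=V'\oplus V''$, where $V''$ is the moved part and $n''=\dim V''\ge s$. Put $K=C_N(V'')$. Apply Lemma \ref{lem:cosets}(2), using minimality on $V'$ and Theorem \ref{thm:coset} on $V''$. By (1) and (2),
\begin{equation}\label{eq:step}
\begin{split}
k(NVx)&\le k(KV')\,k((N/K)V''x)\\
&\le B(K,V')\,c^{n''}q^{n''/2}\le B(G,V)\,(c/\sqrt q)^s.
\end{split}
\end{equation}
Also $k(NV)\le B(G,V)$, by the minimality of $|G|$. Lemmas \ref{lem:cosets}(3) and \ref{lem:perm} now give
\[ k(GV)\le B(G,V)\Bigl(\frac12+\frac32\sum_{s\ge2}(C/\sqrt q)^s\Bigr). \]
For large $q_0$ this is less than $B(G,V)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Choose a minimal counterexample as above. Since $k(G)\le k(K)k(G/K)$, it is irreducible, and by minimality of $n$ it is absolutely irreducible. It is not quasiprimitive, by Theorem \ref{thm:prim} and the inequalities $k(G)\le k(GV)$ and $k(GL(V))\le|V|$.

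Define $N$, and for each $x$ the data $V',V'',K$, as before. Since $k((N/K)x)\le k((N/K)V''x)$, inequality \eqref{eq:step} is replaced by
\[ k(Nx)\le k(K)\,k((N/K)x)\le|V'|\,c^{n''}q^{n''/2}\le|V|(c/\sqrt q)^s. \]
Moreover $k(N)\le|V|$. Lemmas \ref{lem:cosets}(3) and \ref{lem:perm} give $k(G)<|V|$, a contradiction.
\end{proof}

\end{document}
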